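\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{crl}[thm]{Corollary}

\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\P{\mathbb P}
\def\cX{\mathcal X}
\def\cU{\mathcal U}
\def\cJ{\mathcal J}
\def\cH{\mathcal H}
\def\cO{\mathcal O}
\def\cT{\mathcal T}
\def\dbar{\bar\partial}
\def\prt{\partial}
\def\lra{\longrightarrow}
\def\ov#1{\overline{#1}}
\def\si{\sigma}
\def\Si{\Sigma}
\def\la{\lambda}
\def\de{\delta}
\def\ep{\varepsilon}

\begin{document}

\title{Holomorphic Disks and Real Curves\\ in Rationally Connected Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Open Gromov-Witten invariants guarantee the existence of holomorphic disks and real curves when they do not vanish. We show that in a rationally connected manifold the existence problem has a topological answer, whether or not they vanish. Every loop in a real-analytic Lagrangian is a limit of boundaries of holomorphic disks, and every rationally connected fibration over a real or complex curve has the tight approximation property of Benoist and Wittenberg. As corollaries, we obtain a rational curve on every real rationally connected variety without real points, Lang's $C_1$ conjecture for real curves, the weak approximation conjecture of Hassett and Tschinkel, and the integral Hodge conjecture for one-cycles on rationally connected varieties.
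\end{abstract}

\tableofcontents

\section{Introduction}
\label{intro_sec}

Suppose $(X,\omega)$ is a compact K\"ahler manifold and $Y\subset X$ is a compact Lagrangian submanifold. A basic problem is to determine which holomorphic disks in $X$ have boundary on $Y$. If $X$ is a projective variety over $\R$ and $Y$ is a component of $X(\R)$, each such disk is half of a real rational curve. The existence of real rational curves is a meaningful question even if $X(\R)$ is empty.

The main approach to this problem has been to count. In real dimension~6, Welschinger defines invariant counts of real rational curves~\cite{We05} and of unions of disks weighted by the linking numbers of their boundaries~\cite{We13}. Solomon and Tukachinsky~\cite{ST} define disk counts in higher dimensions by algebraic means, and X.~Chen~\cite{Ch} shows that the two constructions agree in dimension~6. A nonzero invariant forces curves to exist, but the invariants often vanish. By \cite[Cor.~1.2]{Ch}, all of those with at least two boundary points vanish if $Y$ is homologically nontrivial. Koll\'ar~\cite{Ko15} gives real configurations in $\P^3$ that lie on no real rational curve of the expected degree. For a real quartic threefold without real points, the existence of a real rational curve of any degree has been an open question; see~\cite{BW20}. The invariants also do not determine which knots and links bound disks, although the weights depend on these links; see~\cite{SZ} for their relation to the Conway polynomial.

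The present paper solves the existence problem for rationally connected $X$, and in particular for all Fano manifolds, provided the degree is left free. The only obstructions are topological. We prove this for sections of a fibration over a curve; see Theorem~\ref{main_thm}. In this generality, the result also settles several conjectures on rational points and algebraic cycles; see Section~\ref{crl_subs}.

The proof is a nonlinear version of the proof of Runge's theorem by Riemann sums. Let $G(x,\cdot)$ be a rational curve that depends holomorphically on $x$ and satisfies $G(x,0)=x$. Let $w$ be a simple pole multiplied by a cutoff function. The map $G(y,w)$ is holomorphic as soon as $y$ solves an inhomogeneous Cauchy-Riemann equation, with the inhomogeneous term supported where the pole is cut off. Many poles with small residues produce terms that approximate any given one weakly. Weak approximation of this term suffices, because the inverse of $\dbar$ is a compact operator.

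The idea of cancelling an error term by grafting many small bubbles is due to Taubes~\cite{Ta}. Donaldson~\cite{Do} relates it to Runge's theorem. The closest earlier work is Gournay's Runge theorem~\cite{Go} for pseudo-holomorphic maps from closed surfaces to manifolds with sufficiently many spheres. Alarc\'on and Forstneri\v{c}~\cite{AF} discuss that theorem and record the corresponding approximation property of rationally connected manifolds as a conjecture. We do not use these results. Our spheres are inserted by an exact formula, so there is no analysis on necks. This is what lets us treat singular fibers, jets, real structures, and boundary conditions together. The formula requires an integrable complex structure, and we make no claims about general almost complex structures or about curves of a prescribed degree.

\subsection{Existence theorem}
\label{thm_subs}

Let $B$ be a compact connected Riemann surface and $\pi\colon\cX\lra B$ be a holomorphic map from a complex manifold. A \textsf{real structure} on $\pi$ is a pair of anti-holomorphic involutions, $c$ on $B$ and $\phi$ on $\cX$, such that $\pi\circ\phi=c\circ\pi$. A section $s$ is \textsf{real} if $\phi\circ s=s\circ c$. We denote the fixed locus of $c$ by $B^c$.

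We treat maps with and without a real structure simultaneously. In the first case, the subsets $K,S,O,Z$ of $B$ below are understood to be $c$-invariant. In the second case, $B^c=\emptyset$ and the word ``real'' is to be ignored.

\begin{thm}\label{main_thm}
Suppose $\pi\colon\cX\lra B$ is a holomorphic submersion, not necessarily proper, $\si$ is a smooth real section of $\pi$, and $K\subsetneq B$ is a compact subset near which $\si$ is holomorphic. Suppose also that the fibers of $\pi$ over $B-(K\cup B^c)$ are rationally connected projective manifolds. For every finite subset $S\subset K\cup B^c$ and every $r\ge0$, there is a sequence of holomorphic real sections $s_n$ of $\pi$ such that
\begin{enumerate}[label=(E\arabic*)]
\item\label{conv_it} $s_n\lra\si$ uniformly on $K$, and $s_n|_{B^c}\lra\si|_{B^c}$ in the $C^\infty$-topology;
\item\label{jet_it} $s_n=\si$ on $S$, and $s_n$ has the same $r$-jet as $\si$ at each point of $S\cap K$;
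\item\label{class_it} $[s_n]-[\si]\in H_2(\cX;\Z)$ is a sum of classes of holomorphic spheres in the fibers of $\pi$.
\end{enumerate}
\end{thm}

Let $\Bbbk$ be $\R$ or $\C$ and $B$ be a smooth projective geometrically connected curve over $\Bbbk$. By a \textsf{rationally connected fibration} over $B$ we mean a projective morphism $\pi\colon\cX\lra B$ from a smooth connected $\Bbbk$-variety whose generic fiber is geometrically rationally connected. Singular fibers are allowed. We identify $B$ and $\cX$ with their manifolds of complex points, which carry a real structure if $\Bbbk=\R$.

\begin{thm}\label{tight_thm}
Suppose $\pi\colon\cX\lra B$ is a rationally connected fibration, $K\subset B$ is compact, and $\si$ is a smooth real section of $\pi$ over a neighborhood of $K\cup B^c$ which is holomorphic near $K$. For every finite subset $S\subset K\cup B^c$ and every $r\ge0$, there is a sequence of algebraic sections $s_n$ of $\pi$ defined over $\Bbbk$ that satisfies \ref{conv_it} and~\ref{jet_it}.
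\end{thm}

The conclusion of Theorem~\ref{tight_thm} is the \textsf{tight approximation property} introduced by Benoist and Wittenberg~\cite{BW21}. They establish it in a number of cases, including homogeneous spaces of connected linear groups, and derive consequences of the kind listed below. The deductions of Corollaries~\ref{real_crl} and~\ref{points_crl} from it follow their ideas.

\subsection{Disks, real curves, and rational points}
\label{crl_subs}

\begin{crl}\label{disk_crl}
Let $X$ be a rationally connected projective manifold and $Y\subset X$ be a compact real-analytic totally real submanifold with $\dim_\R Y=\dim_\C X$. Suppose $\Si$ is a compact connected Riemann surface with nonempty boundary, $S\subset\Si$ is finite, and $\si\colon(\Si,\prt\Si)\lra(X,Y)$ is smooth. Then there are holomorphic maps $s_n\colon(\Si,\prt\Si)\lra(X,Y)$ such that $s_n=\si$ on $S$ and $s_n|_{\prt\Si}\lra\si|_{\prt\Si}$ in the $C^\infty$-topology.
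\end{crl}

Since $X$ is simply connected, every smooth loop in $Y$ is thus a limit of boundaries of holomorphic disks. These disks can be made to pass through finitely many given points of the loop and of $X$. If $\dim_\C X=3$, every oriented link in $Y$ is isotopic to the boundary of a union of holomorphic disks. This holds even if the invariants of~\cite{We13} vanish or are not defined. A diffeomorphism close to the identity carries any compact submanifold to a real-analytic one. Thus, the corollary applies to every compact Lagrangian after an arbitrarily small change of the integrable $\omega$-tame complex structure.

\begin{crl}\label{real_crl}
Let $X$ be a smooth projective geometrically rationally connected variety over $\R$.
\begin{enumerate}[label=(R\arabic*)]
\item\label{loop_it} Every smooth map $\P^1(\R)\lra X(\R)$ is a $C^\infty$-limit of restrictions of morphisms $\P^1_\R\lra X$. In particular, real rational curves generate $H_1(X(\R);\Z_2)$.
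\item\label{conic_it} If $X(\R)=\emptyset$, there is a nonconstant morphism from the conic $x^2+y^2+z^2=0$ to $X$.
\end{enumerate}
\end{crl}

Statement~\ref{loop_it} is due to Bochnak and Kucharz~\cite{BK} if $X$ is rational over $\R$. Koll\'ar~\cite{Ko04} shows that finitely many points of one component of $X(\R)$ lie on a real rational curve. Statement~\ref{conic_it} answers a question raised in~\cite{AK}. It applies to every smooth real quartic threefold without real points; curves of even genus on such threefolds are constructed in~\cite{BW20}.

\begin{crl}\label{points_crl}
Let $\pi\colon\cX\lra B$ be a rationally connected fibration over $\Bbbk$.
\begin{enumerate}[label=(P\arabic*)]
\item\label{GHS_it} If $\Bbbk=\R$, then $\pi$ has a section defined over $\R$ if and only if the map $\cX(\R)\lra B(\R)$ has a smooth section.
\item\label{Lang_it} If $\Bbbk=\R$ and $B(\R)=\emptyset$, then the field $\R(B)$ is $C_1$: every form of degree $e\ge1$ in more than $e$ variables over $\R(B)$ has a nontrivial zero.
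\item\label{WA_it} If $\Bbbk=\C$, or if $\Bbbk=\R$ and $B(\R)=\emptyset$, then the generic fiber of $\pi$ satisfies weak approximation at all places of $\Bbbk(B)$.
\end{enumerate}
\end{crl}

Statement~\ref{GHS_it} is the real analogue of the theorem of Graber, Harris, and Starr~\cite{GHS}. Statement~\ref{Lang_it} is the case of curves in a conjecture of Lang~\cite{La}; it is classical for $e=2$ and for odd $e$. Over $\C$, \ref{WA_it} is conjectured by Hassett and Tschinkel~\cite{HT}, who prove it at places of good reduction.

\begin{crl}\label{Hodge_crl}
If $X$ is a rationally connected projective manifold, then classes of rational curves generate $H_2(X;\Z)$. In particular, the integral Hodge conjecture holds for one-cycles on $X$.
\end{crl}

Voisin proves the last statement for threefolds~\cite{Vo06}. She deduces it in all dimensions from the Tate conjecture for surfaces over finite fields~\cite{Vo13}.

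\section{Preliminaries}
\label{prelim_sec}

Section~\ref{RC_subs} lists the facts about rationally connected varieties that we use and constructs the families of spheres. In Section~\ref{chart_subs}, we write the Cauchy-Riemann equation near a smooth section in a semilinear form. Section~\ref{real_subs} reduces Theorem~\ref{main_thm} to the case $B^c\subset K$. Throughout, $T^v\subset T\cX$ is the kernel of $d\pi$, and $d$ is its complex rank.

\subsection{Rational curves}
\label{RC_subs}

All varieties below are in characteristic zero.
\begin{enumerate}[label=(RC\arabic*)]
\item\label{sc_it} A rationally connected projective manifold $X$ is simply connected. If $\dim X>0$ and $x\in X$, there is a morphism $g\colon\P^1\lra X$ with $g(0)=x$ and $g^*TX$ ample; see \cite[Cor.~4.18, Thm.~4.27]{De}.
\item\label{def_it} In a smooth projective family over a connected base, all fibers are rationally connected if one is; see \cite[IV.3.11]{Ko96}. Smooth Fano varieties are rationally connected; see \cite[V.2.13]{Ko96}.
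\item\label{sec_it} A rationally connected fibration over a complex curve has a section~\cite{GHS}.
\item\label{HX_it} Suppose a projective variety over a field $k$ maps onto a smooth curve with geometrically rationally connected generic fiber. The fiber over each $k$-point then contains a geometrically irreducible and geometrically rationally connected $k$-subvariety~\cite{HX}.
\end{enumerate}
Only \ref{sc_it} enters the proof of Theorem~\ref{main_thm}.

Let $\pi\colon\cX\lra B$ be a holomorphic submersion. A \textsf{family of spheres} on an open subset $W\subset\cX$ is a holomorphic map
$$G\colon W\times\P^1\lra\cX\qquad\hbox{such that}\qquad \pi\big(G(x,w)\big)=\pi(x),\quad G(x,0)=x.$$
Its \textsf{velocity} at $x\in W$ is the vector $\prt_wG(x,0)\in T^v_x$.

\begin{lmm}\label{span_lmm}
Suppose the fiber $X$ of $\pi$ through $x$ is a rationally connected projective manifold. Then the velocities at $x$ of the families of spheres defined near $x$ span $T_x^v$.
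\end{lmm}

\begin{proof}
We can assume that $d>0$. Let $g$ be as in~\ref{sc_it}. Since $H^1(g^*TX\otimes\cO(-2))=0$, the morphisms $\P^1\lra X$ near $g$ that send $0$ to $x$ form a manifold, and the derivative at $0$ is a submersion from this manifold to $T_xX$. These derivatives therefore span $T_xX$. Ampleness is an open condition, so it remains to show that every $g$ as in~\ref{sc_it} equals $G(x,\cdot)$ for some family $G$.

The bundle $g^*T\cX$ is an extension of $\cO$ by $g^*TX$. Thus, $H^1(g^*T\cX\otimes\cO(-1))=0$. The holomorphic maps $\P^1\lra\cX$ near $g$ then form a complex manifold, on which the evaluation at $0$ is a submersion to $\cX$. Each of these maps lies in a fiber, because its composition with $\pi$ takes values in a coordinate disk. A local holomorphic section of the evaluation map through $g$ is the required family.
\end{proof}

\subsection{Charts along a section}
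\label{chart_subs}

If $y$ is a section of $\pi$, then $\dbar y$ is a $(0,1)$-form on $B$ with values in $y^*T^v$. For a fiber-preserving map $\Phi$ defined on an open subset of a vector bundle, we denote its derivative along the fibers by $\Phi_\xi$.

\begin{lmm}\label{chart_lmm}
Let $\si$ be a smooth real section of $\pi$ which is holomorphic near a finite set $S$, and let $r\ge0$. There exist a holomorphic vector bundle $E\lra B$, a neighborhood $\cU\subset E$ of the zero section, and smooth maps
$$\Phi\colon\cU\lra\cX\qquad\hbox{and}\qquad A\colon\cU\lra\Lambda^{0,1}T^*B\otimes E$$
over $B$, holomorphic along the fibers, with the following properties.
\begin{enumerate}[label=(\arabic*)]
\item $\Phi$ restricts to $\si$ on the zero section, and $\Phi_\xi$ is invertible over $B-S$.
\item Every $W^{1,6}$-section $\xi$ of $E$ with values in $\cU$ satisfies
\begin{equation}\label{chart_e}
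\dbar(\Phi\circ\xi)=\Phi_\xi\big(\dbar\xi+A(\xi)\big).
\end{equation}
\item $A$ vanishes over a neighborhood of $S$. If $\xi$ is holomorphic near $S$, then $\Phi\circ\xi$ and $\si$ have the same $r$-jets at $S$.
\end{enumerate}
In the real case, $E$ has a conjugation with respect to which $\Phi$ and $A$ are equivariant.
\end{lmm}

\begin{proof}
Let $E_0=\si^*T^v$. This bundle is naturally holomorphic near $S$. We extend its $\dbar$-operator from a neighborhood of $S$ to all of $B$, equivariantly in the real case. Every such operator on a Riemann surface defines a holomorphic structure.

In holomorphic coordinates $(t,x)$ on $\cX$ with $\pi=t$, the formula $x-\si(t)$ defines a map to $E_0$. This map is holomorphic along the fibers, vanishes on the image of $\si$, and has fiber derivative the identity there. These properties are preserved by convex combinations with coefficients pulled back from $B$ and by averaging over the real structure. We thus obtain such a map $\Psi$ on a neighborhood of $\si(B)$. We take the partition of unity to be locally constant near $S$, so that $\Psi$ is holomorphic over a neighborhood of $S$. Let $\Phi_0$ be its inverse near the zero section.

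In coordinates and in a holomorphic trivialization of $E_0$,
$$\prt_{\bar t}\big(\Phi_0(t,\xi(t))\big)=(\Phi_0)_\xi\,\prt_{\bar t}\xi+\prt_{\bar t}\Phi_0.$$
This gives \eqref{chart_e} for $\Phi_0$, with $A_0=(\Phi_0)_\xi^{-1}(\prt_{\bar t}\Phi_0)\,d\bar t$. The map $A_0$ is holomorphic along the fibers and vanishes near $S$.

Let $E=E_0\otimes\cO(-(r+1)S)$ and $\iota\colon E\lra E_0$ be the natural homomorphism. We take $\Phi=\Phi_0\circ\iota$. We take $A=\iota^{-1}\circ A_0\circ\iota$ away from $S$ and $A=0$ near $S$.
\end{proof}

By~\eqref{chart_e}, the form $A(0)$ vanishes on every open set on which $\si$ is holomorphic.

\begin{lmm}\label{linear_lmm}
Let $P$ be a smooth $(0,1)$-form on $B$ with values in $\textnormal{End}_\C E$ and $O\subset B$ be a nonempty open subset. There is a finite-dimensional space $F$ of smooth $E$-valued $(0,1)$-forms with compact support in $O$ such that the operator
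$$W^{1,6}(E)\oplus F\lra L^6\big(\Lambda^{0,1}T^*B\otimes E\big),\qquad(\xi,\la)\longmapsto\dbar\xi+P\xi+\la,$$
has a bounded right inverse $Q$. The operator $Q$ is compact as a map to $C^{1/2}(E)\oplus F$. If $P$ is real, then $F$ and $Q$ can be chosen to be compatible with the conjugations.
\end{lmm}

\begin{proof}
The Fredholm operator $\dbar+P$ defines another holomorphic structure on $E$. Its cokernel is dual to the space of holomorphic $E^*$-valued one-forms for this structure. A nonzero such form does not vanish identically on $O$. Thus, finitely many forms supported in $O$ span the cokernel. In the real case, we add their conjugates to $F$ and average $Q$. The space $W^{1,6}$ embeds into $C^{2/3}$, and hence compactly into $C^{1/2}$.
\end{proof}

\subsection{The real locus}
\label{real_subs}

\begin{lmm}\label{real_lmm}
In the setting of Theorem~\ref{main_thm}, there is a sequence of smooth real sections homotopic to $\si$, each holomorphic near $K\cup B^c$, that satisfies \ref{conv_it} and~\ref{jet_it}.
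\end{lmm}

\begin{proof}
There is nothing to prove if $B^c=\emptyset$. Otherwise, we modify $\si$ in three steps and pass to a diagonal sequence.

\emph{Step 1.} Let $z\in S-K$, so that $z\in B^c$. Choose equivariant holomorphic coordinates $(t,x)$ centered at $\si(z)$, with $\pi=t$. Let $p_m(t)$ be the Taylor polynomial of order $m$ of $\si|_{B^c}$ at $t=0$; its coefficients are real. Let $\rho$ be a compactly supported cutoff function equal to~1 near~0. The real section
$$\si+\rho(|t|/\de)(p_m-\si)$$
is holomorphic near $z$ and equals $\si$ at $z$. As $\de\lra0$, it converges to $\si$ uniformly on $B$ and in $C^m$ on $B^c$. We can thus add $z$ to $K$ and assume that $S\subset K$.

\emph{Step 2.} Take a chart as in Lemma~\ref{chart_lmm}. The equation $\dbar\xi+A(\xi)=0$ expresses the derivative of $\xi$ normal to $B^c$ in terms of $\xi$ and its tangential derivative. It therefore has a unique formal solution along $B^c$, with smooth coefficients, that vanishes on $B^c$. By uniqueness, this solution is real and is zero near $K\cap B^c$. By Borel's theorem, it is the Taylor series of a smooth real section $\xi_0$, which we can take to be small and zero near $K$.

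Replacing $\si$ with $\Phi\circ\xi_0$ does not change it on $B^c$ or near $K$. After choosing a new chart, we can thus assume that $A(0)$ vanishes to infinite order along $B^c$.

\emph{Step 3.} Let $\rho_n$ be $c$-invariant cutoff functions equal to~1 near $B^c$, supported within distance $1/n$ of $B^c$, and satisfying $|\nabla^k\rho_n|\le C_kn^k$. By Step~2, $\rho_nA(0)\lra0$ in $C^\infty$. Apply Lemma~\ref{linear_lmm} to the fiber derivative $P$ of $A$ along the zero section and to an open set $O$ disjoint from $K\cup B^c$. By the Implicit Function Theorem, the equation
$$\dbar\xi+A(\xi)-A(0)+\la=-\rho_nA(0)$$
has real solutions $(\xi_n,\la_n)$ for all large $n$ which converge to $0$ in $W^{1,6}(E)\oplus F$. By elliptic estimates, they converge to $0$ in $C^\infty$. Near $K\cup B^c$, both $\la_n$ and $(1-\rho_n)A(0)$ vanish. Thus, $\Phi\circ\xi_n$ is holomorphic there. It has the required jets by Lemma~\ref{chart_lmm}.
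\end{proof}

\section{Proof of Theorem~\ref{main_thm}}
\label{proof_sec}

By Lemma~\ref{real_lmm} and a diagonal argument, we can replace $K$ with $K\cup B^c$, which is still a proper subset of $B$. We thus assume that $S\cup B^c\subset K$ and that $\si$ is holomorphic near $K$. We construct holomorphic real sections that satisfy \ref{jet_it} and~\ref{class_it} and converge to $\si$ uniformly on a neighborhood of $K$. Property~\ref{conv_it} then follows from the Cauchy estimates.

We fix a chart $(E,\Phi,A)$ as in Lemma~\ref{chart_lmm} and invariant metrics on $B$ and $E$. We also fix a nonempty open set $O$ and a compact set $Z$ with
$$O\cup\textnormal{supp}\,A(0)\subset Z\subset B-K.$$

\subsection{Poles and inhomogeneous terms}
\label{poles_subs}

Let $z\in Z$. By Lemma~\ref{span_lmm}, there are $d$ families of spheres whose velocities at $\si(z)$ form a basis. They are defined and have independent velocities along $\si$ over a small closed coordinate disk around $z$ in $B-K$. Finitely many of the corresponding open disks cover $Z$. We list the resulting data as
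$$(U_j,t_j,G_j),\qquad j\in\cJ,$$
where $U_j$ is a disk, $t_j$ is a holomorphic coordinate near $\ov{U}_j$, and $G_j$ is a family of spheres defined near $\si(\ov U_j)$. Each disk appears $d$ times in this list. In the real case, we add a new entry $\bar j$ for each $j$, with
$$U_{\bar j}=c(U_j),\qquad t_{\bar j}=\ov{t_j\circ c},\qquad G_{\bar j}(x,w)=\phi\big(G_j(\phi(x),\ov w)\big).$$

Denote by $\prt_xG_j$ the derivative of $G_j$ in the $T^v$-directions of its first argument. It is the identity if $w=0$. Thus, there is $\de_0>0$ such that the equation
\begin{equation}\label{V_e}
\prt_xG_j(x,w)\,\Phi_\xi(z,\xi)\,V_j(z,\xi,w)=\prt_wG_j(x,w),\qquad\hbox{where}\quad x=\Phi(z,\xi),
\end{equation}
defines a vector $V_j(z,\xi,w)\in E_z$ for all $z\in\ov U_j$ and $|\xi|,|w|\le\de_0$. This vector is smooth in all variables and holomorphic in $(\xi,w)$. The vectors $V_j(z,0,0)$ correspond to the velocities under $\Phi_\xi$.

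Let $\eta$ be a smooth $E$-valued $(0,1)$-form supported in $Z$. Using a partition of unity and expanding in the frames of velocities, we write
\begin{equation}\label{split_e}
\eta=\sum_{j\in\cJ}a_j(\eta)\,V_j(\cdot,0,0).
\end{equation}
Here $a_j(\eta)$ is a smooth scalar $(0,1)$-form supported in a fixed compact subset $Z_j\subset Z\cap U_j$. The map $\eta\mapsto a_j(\eta)$ is linear and is bounded in the supremum norm $\|\cdot\|_\infty$. By averaging, we arrange that $Z_{\bar j}=c(Z_j)$ and that $a_{\bar j}(\eta)=\ov{c^*a_j(\eta)}$ for real $\eta$.

The next proposition approximates the forms $a_j(\eta)$ by cut-off poles with disjoint supports. It is proved in Section~\ref{sums_subs}.

\begin{prp}\label{sums_prp}
There is $C>0$ with the following property. For every sufficiently small $\ell>0$, there are finitely many pairwise disjoint closed disks $D_k\subset U_{j(k)}$ within distance $\ell$ of $Z$, smaller disks $D_k'\subset D_k$ with centers $p_k$, and smooth maps $w_k=w_k(\eta)\colon D_k\lra\P^1$ such that the following hold.
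\begin{enumerate}[label=(\arabic*)]
\item The map $w_k$ vanishes near $\prt D_k$ and equals $\ep_k/(t_{j(k)}-t_{j(k)}(p_k))$ on $D_k'$ for some $\ep_k\in\C$. On $D_k-D_k'$, it is finite, depends linearly on $\eta$, and satisfies
$$|w_k|\le C\ell\|\eta\|_\infty,\qquad|\dbar w_k|\le C\|\eta\|_\infty.$$
\item Extend $\dbar w_k$ by zero from $D_k-D_k'$ to $B$. For each $j\in\cJ$ and each continuous $(1,0)$-form $\theta$ on $\ov U_j$,
$$\int_{U_j}\Big(\sum_{j(k)=j}\dbar w_k-a_j(\eta)\Big)\wedge\theta\lra0\qquad\hbox{as}\quad\ell\lra0,$$
uniformly over $\|\eta\|_\infty\le1$.
\item In the real case, the indices come in pairs $k,\bar k$ with $j(\bar k)=\ov{j(k)}$ and $D_{\bar k}=c(D_k)$. If $\eta$ is real, then $w_{\bar k}=\ov{w_k\circ c}$.
\end{enumerate}
\end{prp}

\subsection{Main argument}
\label{main_subs}

Let $\eta_0=-A(0)$. Define the complex-linear zeroth-order operator
$$P=\frac{\prt}{\prt\xi}\Big(A(\xi)+\sum_ja_j(\eta_0)V_j(\cdot,\xi,0)\Big)\Big|_{\xi=0}.$$
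Let $F$ and $Q$ be as in Lemma~\ref{linear_lmm} for this $P$ and for $O$. We denote by $\cH$ the Banach space of real elements of $C^{1/2}(E)\oplus F$, with a norm that dominates the supremum norms.

For $h=(\xi,\la)\in\cH$ with $\|h\|\le\de_0$, let $w_k=w_k(\eta_0+\la)$ and
\begin{align*}
R_0(h)&=A(\xi)+\sum_ja_j(\eta_0+\la)\,V_j(\cdot,\xi,0),\\
R_\ell(h)&=A(\xi)+\sum_kV_{j(k)}(\cdot,\xi,w_k)\,\dbar w_k\,.
\end{align*}
The $k$-th term of the last sum is taken to be zero outside $D_k-D_k'$. By Proposition~\ref{sums_prp}, $R_\ell(h)$ is defined for all small $\ell$, is real, and is bounded in $L^\infty$ uniformly in $\ell$ and $h$. We solve the equation
\begin{equation}\label{main_e}
\dbar\xi+R_\ell(\xi,\la)=0
\end{equation}
and then convert the solution into a holomorphic section.

\medskip\noindent
\emph{Step 1: comparison of $R_\ell$ with $R_0$.} We claim that
\begin{equation}\label{error_e}
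e_\ell\equiv\sup_{\|h\|\le\de_0}\big\|Q\big(R_\ell(h)-R_0(h)\big)\big\|\lra0\qquad\hbox{as}\quad\ell\lra0.
\end{equation}
Let $\ell_n\lra0$ and $h_n=(\xi_n,\la_n)$ with $\|h_n\|\le\de_0$. By the Arzel\`a-Ascoli Theorem, we can pass to a subsequence so that $\xi_n$ converges uniformly to a continuous section $\xi$. Since $w_k=O(\ell_n)$ on $D_k-D_k'$, the form $R_{\ell_n}(h_n)-R_0(h_n)$ differs from
$$\sum_j\Big(\sum_{j(k)=j}\dbar w_k-a_j(\eta_0+\la_n)\Big)V_j(\cdot,\xi,0)$$
by a term that tends to zero uniformly. By Proposition~\ref{sums_prp}, the displayed forms are bounded in $L^\infty$ and their pairings with every continuous test form tend to zero. They thus converge to zero weakly in $L^6$. The compact operator $Q$ takes weakly convergent sequences to norm convergent ones. This proves~\eqref{error_e}.

\medskip\noindent
\emph{Step 2: solution of~\eqref{main_e}.} By~\eqref{split_e}, $R_0(0)=A(0)+\eta_0=0$, and the derivative of $R_0$ at $0$ is $(\xi,\la)\mapsto P\xi+\la$. Therefore,
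$$\big\|Q\big(R_0(h)-P\xi-\la\big)\big\|\le C_1\|h\|^2$$
for some constant $C_1$. The continuous map
$$\cT_\ell(h)=-Q\big(R_\ell(h)-P\xi-\la\big)$$
thus satisfies $\|\cT_\ell(h)\|\le C_1\|h\|^2+e_\ell$. If $\ell$ is small, it takes the closed ball of radius $2e_\ell+\ell$ in $\cH$ to itself. The image of this ball is relatively compact, because $Q$ is compact.

By Schauder's Fixed Point Theorem, $\cT_\ell$ has a fixed point $h_\ell=(\xi_\ell,\la_\ell)$ in this ball. It lies in the image of $Q$, so that $\xi_\ell\in W^{1,6}(E)$ and
$$\dbar\xi_\ell+P\xi_\ell+\la_\ell=-R_\ell(h_\ell)+P\xi_\ell+\la_\ell.$$
Thus, $h_\ell$ solves~\eqref{main_e}. By~\eqref{error_e}, $h_\ell\lra0$ as $\ell\lra0$.

\medskip\noindent
\emph{Step 3: insertion of the spheres.} Let $y=\Phi\circ\xi_\ell$ and $w_k=w_k(\eta_0+\la_\ell)$. Define
\begin{equation}\label{graft_e}
s_\ell(z)=\begin{cases}
G_{j(k)}\big(y(z),w_k(z)\big),&\hbox{if}~z\in D_k;\\
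y(z),&\hbox{if}~z\notin\bigcup_kD_k.
\end{cases}
\end{equation}
The disks are disjoint, $w_k=0$ near $\prt D_k$, and $G_j(x,0)=x$. Thus, $s_\ell$ is a well-defined continuous section of $\pi$ of class $W^{1,6}$. It is real by Proposition~\ref{sums_prp}(3). We check that it is holomorphic.

By \eqref{chart_e} and~\eqref{main_e}, $\dbar y=0$ outside the annuli $D_k-D_k'$. This gives $\dbar s_\ell=0$ outside the disks $D_k$. On the interior of $D_k'$, both $y$ and $w_k\colon D_k'\lra\P^1$ are holomorphic. Since $G_{j(k)}$ is holomorphic for all $w\in\P^1$, the section $s_\ell$ is holomorphic there, including at $p_k$. On $D_k-D_k'$, with $j=j(k)$,
$$\dbar y=-\Phi_\xi\,V_j(\cdot,\xi_\ell,w_k)\,\dbar w_k\,.$$
Along with~\eqref{V_e}, this gives
$$\dbar s_\ell=\prt_xG_j\,\dbar y+\prt_wG_j\,\dbar w_k=0.$$
Thus, $\dbar s_\ell=0$ almost everywhere, and so $s_\ell$ is holomorphic on all of $B$.

\medskip\noindent
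\emph{Step 4: properties of $s_\ell$.} For small $\ell$, the disks $D_k$ are disjoint from a fixed neighborhood of $K$. On this neighborhood, $s_\ell=\Phi\circ\xi_\ell$ converges uniformly to $\si$. The form $R_\ell(h_\ell)$ vanishes near $S$, so that $\xi_\ell$ is holomorphic there. Lemma~\ref{chart_lmm}(3) then gives~\ref{jet_it}.

The section $y$ is homotopic to $\si$. If $\ep_k=0$, then $w_k$ vanishes on $D_k'$ and takes values in $\C$ on all of $D_k$, so it is null-homotopic relative to $\prt D_k$. If $\ep_k\neq0$, then $w_k$ has exactly one pole, which is simple. In the latter case, the difference of the graphs of $w_k$ and of $0$ is a cycle in $D_k\times\P^1$ homologous to $\{p_k\}\times\P^1$. Applying the map $(z,w)\mapsto G_{j(k)}(y(z),w)$, we obtain
$$[s_\ell]-[\si]=\sum_{\ep_k\neq0}\big[G_{j(k)}\big(y(p_k),\cdot\big)\big]\in H_2(\cX;\Z).$$
This is~\ref{class_it}, and the proof of Theorem~\ref{main_thm} is complete. \qed

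\subsection{Riemann sums}
\label{sums_subs}

\begin{proof}[Proof of Proposition~\ref{sums_prp}]
We denote by $B_\de(q)$ the open ball of radius $\de$ about $q$ in $B$. Choose a maximal subset $\{q_\nu\}$ of $Z$ whose points are at mutual distance at least $\ell$. The balls $B_{\ell/2}(q_\nu)$ are disjoint, and the balls $B_\ell(q_\nu)$ cover $Z$. Thus, there are $O(\ell^{-2})$ points $q_\nu$, and $Z$ is a disjoint union of Borel sets $C_\nu\subset B_\ell(q_\nu)$.

In the real case, $c$ acts freely on $Z$ because $B^c\subset K$. We take $2\ell$ smaller than the minimal distance between $z$ and $c(z)$ for $z\in Z$, and we select the points and the sets $C_\nu$ in conjugate pairs.

The indices $k$ are the pairs $(j,\nu)$ with $C_\nu\cap Z_j\neq\emptyset$, and $j(k)=j$. If $\ell$ is small, then $B_\ell(q_\nu)\subset U_j$ for every such pair. The set $\cJ$ is finite, and the coordinates $t_j$ distort distances by bounded factors. Thus, there is $\kappa>0$, independent of $\ell$, such that $B_{\ell/2}(q_\nu)$ contains pairwise disjoint disks
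$$D_k=\big\{|t_j-t_j(p_k)|\le\kappa\ell\big\},$$
one for each index $k=(j,\nu)$ with the given $\nu$. In the real case, we choose these disks for one point $q_\nu$ in each conjugate pair and take their conjugates for the other. Let $D_k'$ be the concentric disk of radius $\kappa\ell/2$.

Fix a smooth function $\chi$ on $\R$ which equals $1$ on $(-\infty,1/2]$ and $0$ on $[3/4,\infty)$. For $k=(j,\nu)$, let $t=t_j-t_j(p_k)$ and
$$\ep_k=-\frac1{2\pi i}\int_{C_\nu}a_j(\eta)\wedge dt_j,\qquad w_k=\chi\Big(\frac{|t|}{\kappa\ell}\Big)\frac{\ep_k}{t}\,.$$
The area of $C_\nu$ is $O(\ell^2)$, and so $|\ep_k|\le C'\ell^2\|\eta\|_\infty$ for some constant $C'$. This gives~(1). Since $c$ reverses the orientation, $\ep_{\bar k}=\ov{\ep_k}$ if $\eta$ is real. This gives~(3).

By Stokes' Theorem,
\begin{equation}\label{residue_e}
\int_{D_k-D_k'}\dbar w_k\wedge dt_j=-\int_{\prt D_k'}w_k\,dt_j=-2\pi i\,\ep_k=\int_{C_\nu}a_j(\eta)\wedge dt_j\,.
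\end{equation}
Write $\theta=g\,dt_j$. By~\eqref{residue_e}, the integral in~(2) equals the sum over the indices $k=(j,\nu)$ of
$$\int_{D_k-D_k'}\big(g-g(q_\nu)\big)\dbar w_k\wedge dt_j-\int_{C_\nu}\big(g-g(q_\nu)\big)a_j(\eta)\wedge dt_j\,.$$
Each term is bounded by a constant times $\ell^2\|\eta\|_\infty$ times the oscillation of $g$ on $B_\ell(q_\nu)$. There are $O(\ell^{-2})$ terms, and $g$ is uniformly continuous. This gives~(2).
\end{proof}

\section{Proofs of the applications}
\label{appl_sec}

\subsection{Algebraic sections}
\label{tight_subs}

\begin{proof}[Proof of Theorem~\ref{tight_thm}]
Holomorphic sections of $\pi$ are algebraic, and real ones are defined over $\R$. We can thus assume that $K\neq B$. Let $\Delta\subset B$ be the finite set of critical values of $\pi$. By \ref{sc_it} and~\ref{def_it}, the fibers over $B-\Delta$ are rationally connected and simply connected.

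By~\ref{sec_it}, $\pi$ has a local holomorphic section near every point of $B$. We choose one at each point of $\Delta-(K\cup B^c)$, with conjugate choices at conjugate points. We shrink the domain of $\si$ away from these points, extend $\si$ by the chosen sections, and add the points to $K$. Thus, we can assume that $\Delta\subset K\cup B^c$.

Let $N$ be an invariant compact subsurface of the domain of $\si$ that contains $K\cup B^c$ in its interior. Over the closure $N'$ of $B-N$, the map $\pi$ is a smooth fiber bundle with connected and simply connected fibers. In the real case, $c$ acts freely on $N'$, and real sections over $N'$ correspond to sections of the quotient bundle over the surface $N'/c$. In either case, the base is two-dimensional, so there is no obstruction to extending a section from its boundary. After smoothing, we obtain a smooth real section over all of $B$ that equals $\si$ near $K\cup B^c$.

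A smooth section takes values in the open subset $\cX^\circ\subset\cX$ on which $\pi$ is a submersion. This subset contains all smooth fibers. The claim now follows from Theorem~\ref{main_thm} applied to $\cX^\circ\lra B$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{points_crl}]
A section defined over $\R$ restricts to a smooth section over $B(\R)$. Conversely, a smooth section of $\cX(\R)\lra B(\R)$ takes values in $\cX^\circ$. Choose a $\phi$-invariant complement to $T^v$ in $T\cX^\circ$. Lifting the short geodesics normal to $B^c$ horizontally, we extend the section to a smooth real section near $B^c$. Theorem~\ref{tight_thm} with $K=\emptyset$ then gives~\ref{GHS_it}.

Suppose $B(\R)=\emptyset$. Every smooth projective geometrically rationally connected variety over $\R(B)$ is the generic fiber of a rationally connected fibration, by resolution of singularities. By~\ref{GHS_it}, it has a rational point. Let $H\subset\P^m$ be a hypersurface of degree $e\le m$ over $\R(B)$; we can assume that $e\ge2$. It is a member of a pencil whose general member is a smooth Fano hypersurface. By \ref{def_it} and~\ref{HX_it}, $H$ contains a geometrically irreducible and geometrically rationally connected subvariety defined over $\R(B)$. A resolution of this subvariety has a rational point, and therefore so does $H$. This proves~\ref{Lang_it}.

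Under the assumptions of~\ref{WA_it}, $B^c=\emptyset$. A point of the generic fiber over the completion of $\Bbbk(B)$ at a place is a formal section of $\pi$ at a point of $B$, or a conjugate pair of such sections. Since $\cX$ is smooth, a formal section passes through $\cX^\circ$. Truncating it in local coordinates, we obtain a local holomorphic section with the same $r$-jet. Given such data at finitely many places, Theorem~\ref{tight_thm} with $K=S$ provides a section over $\Bbbk$ with the prescribed $r$-jets. As $r$ is arbitrary, this proves~\ref{WA_it}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{real_crl}]
Let $\gamma\colon\P^1(\R)\lra X(\R)$ be smooth. Its composition with a conjugation-invariant retraction of an annulus onto $\P^1(\R)$ defines a smooth real section of $\P^1\times X\lra\P^1$ near $\P^1(\R)$. Theorem~\ref{tight_thm} with $K=\emptyset$ gives~\ref{loop_it}.

Let $B$ be the conic in~\ref{conic_it}. Since $B(\R)=\emptyset$, statement~\ref{GHS_it} for $B\times X\lra B$ provides a morphism $B\lra X$ over $\R$. If it were constant, its image would be a real point of $X$.
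\end{proof}

\begin{proof}[Proof of Corollary~\ref{Hodge_crl}]
By~\ref{sc_it} and the Hurewicz Theorem, each $\alpha\in H_2(X;\Z)$ is represented by a smooth map $\P^1\lra X$. Apply Theorem~\ref{main_thm} to its graph in $\P^1\times X$, with $K=\emptyset$ and no real structure. Pushing~\ref{class_it} forward to $X$ expresses $\alpha$ as the class of a morphism $\P^1\lra X$ minus a sum of classes of such morphisms.
\end{proof}

\subsection{Boundary conditions}
\label{disk_subs}

\begin{proof}[Proof of Corollary~\ref{disk_crl}]
Near each of its points, $Y$ corresponds to $\R^d\subset\C^d$ in some holomorphic chart. The local conjugations agree near $Y$ by the identity theorem. They define an anti-holomorphic involution $\tau$, with fixed locus $Y$, on a neighborhood $W$ of $Y$ in $X$.

Let $B$ be the double of $\Si$ and $c$ be its natural involution, so that $B^c=\prt\Si$. Let $B_0$ be an invariant open collar of $B^c$, $\Si^\circ$ be the interior of $\Si$, and $\ov X$ be $X$ with the conjugate complex structure. We form $\cX$ from the three complex manifolds
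$$\Si^\circ\times X,\qquad c(\Si^\circ)\times\ov X,\qquad B_0\times W.$$
A point $(z,x)\in B_0\times W$ is identified with the point $(z,x)$ of the first manifold if $z\in\Si^\circ$, and with the point $(z,\tau(x))$ of the second if $z\in c(\Si^\circ)$. These identifications are holomorphic and commute with the projections to $B$. Any two points of one fiber lie in a common piece, and so $\cX$ is Hausdorff. The projection $\cX\lra B$ is a holomorphic submersion whose fibers over $B-B^c$ are $X$ and $\ov X$. It has the real structure given by $(z,x)\mapsto(c(z),x)$ on the first two pieces and by $(z,x)\mapsto(c(z),\tau(x))$ on the third.

Without changing $\si$ on $\prt\Si\cup S$, we deform it to be constant near each point of $S\cap\Si^\circ$ and to factor through an invariant retraction onto $\prt\Si$ near the boundary. It then extends by reflection to a smooth real section of $\cX$. This section is holomorphic near the finite set $K$ consisting of $S\cap\Si^\circ$ and its conjugate.

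Apply Theorem~\ref{main_thm} with the finite set $S\cup c(S)$. A holomorphic real section of $\cX$ restricts to a holomorphic map $\Si\lra X$, and its values on $\prt\Si$ are fixed by $\tau$ and so lie in $Y$. The remaining claims are \ref{conv_it} and~\ref{jet_it}.
\end{proof}

\end{document}
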